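# The sharp dependence on ε in Dvoretzky's theorem for ℓ₁ⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how many points are needed to represent a high-dimensional sphere through its one-dimensional projections. Random directions embed $\ell_2^d$ into $\ell_1^n$ with distortion $1+\varepsilon$ using $n=O(d/\varepsilon^2)$ coordinates. We show that no choice of directions does better: $n\ge c\,d/\varepsilon^2$ is necessary whenever $d\ge\varepsilon^{-2}$, with $c$ an absolute constant. Up to a power of $\log(1/\varepsilon)$, the bound persists for all $d\ge C\log(1/\varepsilon)$. The proof has two parts. First, the duality between powers of the distance and their Fourier transforms, which underlies the support points of Mak and Joseph, replaces distortion by a discrepancy with a positive definite kernel. Second, the energy of the point set forces the Hessian of the resulting potential to have a large trace norm. Two applications are given: (a) Euclidean sections of $\ell_p^n$ and approximation of the ball by zonotopes, and (b) the minimal spherical cap discrepancy in high dimensions.

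## 1. Introduction

This paper asks whether optimized point sets can represent the uniform distribution on a high-dimensional sphere better than a Monte Carlo (MC) sample. The classical form of the question comes from Dvoretzky's theorem. Let $n_p(d,\varepsilon)$ be the least $n$ for which there are $\mathbf a_1,\dots,\mathbf a_n\in\mathbb R^d$ with

$$
\|y\|\le\Big(\sum_{i=1}^n|\mathbf a_i\cdot y|^p\Big)^{1/p}\le(1+\varepsilon)\|y\|\qquad\text{for all }y\in\mathbb R^d. \tag{1}
$$

For $p=1$, this is also the least number of segments whose Minkowski sum approximates the Euclidean ball within a factor $1+\varepsilon$. The problem is to find the joint dependence of $n_p(d,\varepsilon)$ on $d$ and $\varepsilon$.

Earlier work falls into two groups. The first lets the dimension grow and uses random directions. Figiel, Lindenstrauss and Milman [7] showed that $n_p(d,\varepsilon)$ is linear in $d$ for $1\le p<2$. Gordon [10] and Schechtman [20] sharpened the dependence on $\varepsilon$ to

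$$
n_p(d,\varepsilon)\le C\,d/\varepsilon^2,\qquad 1\le p<2. \tag{2}
$$

Random sections are now well understood [18], but their analysis does not exclude better, non-random ones.

The second group fixes the dimension and uses spherical harmonics. Bourgain, Lindenstrauss and Milman [5] proved $n_1(d,\varepsilon)\ge c(d)\,\varepsilon^{-2(d-1)/(d+2)}$, and this order is attained [4, 17, 21]. Optimized points therefore do beat MC in fixed dimension. These lower bounds estimate a mean-square error, which for a random sample is $O(n^{-1/2})$ in every dimension. They cannot yield more than $n\gtrsim\varepsilon^{-2}$. To our knowledge, it has remained open whether the *product* $d\cdot\varepsilon^{-2}$ in (2) is necessary, even for fixed $\varepsilon$ and $d\to\infty$.

We show that it is. For every $p>0$ which is not an even integer, Theorem 4 gives

$$
n_p(d,\varepsilon)\ge c\,\frac{d}{\varepsilon^2}\quad\text{if } d\ge\varepsilon^{-2},
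\qquad
n_p(d,\varepsilon)\ge \frac{c\,d}{\varepsilon^2\log^{3p+4}(1/\varepsilon)}\quad\text{if } d\ge C\log\frac1\varepsilon,
$$

with constants depending only on $p$. The first bound matches (2). Theorem 5 gives the corresponding result for spherical cap discrepancy.

Our starting point is the idea behind the support points of Mak and Joseph [16]. Because the Fourier transform of a power of the distance is another power, a sum of distances can be treated as a positive definite energy, and this energy is tied to integration error by a Koksma–Hlawka inequality. Mak and Joseph use this to show that optimized points improve on MC in fixed dimension, and they leave the high-dimensional behavior open. We use the same duality in the opposite direction. A point set always carries the self-energy of its atoms, which is of order at least $1/n$. The new step is to show that this energy is spread over a constant fraction of the $d$ eigenvalues of a Hessian, and that a single Gaussian perturbation detects all of them at once. This gains the missing factor $\sqrt d$ in the error.

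Section 2 defines a discrepancy adapted to the problem and proves lower bounds for it. Section 3 gives the two applications. Section 4 lists what remains open.

## 2. Ridge discrepancy

### 2.1. Definition

Throughout, $d\ge2$ and $F$ is the uniform distribution on the unit sphere $\mathbb S^{d-1}$. We write $F_n=\sum_{i=1}^n w_i\delta_{x_i}$ for any probability distribution on $n$ points of $\mathbb S^{d-1}$.

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector, matrix or tensor. For matrices, $\|\cdot\|_{\rm op}$ is the operator norm and $\|\cdot\|_{S_q}$ is the $\ell_q$ norm of the singular values. A parameter $p\ge0$ is fixed. The constants $c,C>0$ depend only on $p$ and may change from line to line.

**Definition 1** (Ridge discrepancy). *Let $\xi>0$ be a random variable with density proportional to $\xi^{-1-p}e^{-\xi-1/\xi}$, and let $g(t)=\mathbb E\cos(\xi t)$. The ridge discrepancy of $F_n$ is*

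$$
\Delta_p(F_n)=\sup_{y\in\mathbb R^d}\ \Big(1+\frac{\|y\|}{\sqrt d}\Big)^{-p}\,\Big|\int g(x\cdot y)\,d[F_n-F](x)\Big|.
$$

Note that $\xi$ has moments of all orders and that $g$ is a Schwartz function. The factor $\xi^{-1-p}$ comes from the Fourier transform of $|t|^p$, and the exponential suppresses very low and very high frequencies.

### 2.2. Theoretical properties

We prove three theorems. The first bounds $\Delta_p$ by the two quantities of interest. The second gives a sharp lower bound on $n$ when the accuracy is at least $d^{-1/2}$. The third reaches exponentially small accuracy at the cost of logarithms.

#### 2.2.1. A Koksma–Hlawka-like bound

Let $D(F_n)=\sup_H|F_n(H)-F(H)|$, where $H$ runs over closed half-spaces. This is the spherical cap discrepancy.

**Theorem 1** (Koksma–Hlawka).

*(a) Suppose $p>0$ is not an even integer, and that for some $\lambda>0$ and $\varepsilon\in(0,1]$,*

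$$
\lambda\|y\|^p\le\int|x\cdot y|^p\,dF_n(x)\le\lambda(1+\varepsilon)^p\|y\|^p\quad\text{for all }y. \tag{3}
$$

*Then $\Delta_p(F_n)\le C\varepsilon$.*

*(b) For every $F_n$, we have $\Delta_0(F_n)\le C\,D(F_n)$.*

*Proof.* Consider part (a). Averaging over rotations of $y$ shows that (3) also holds with $F$ in place of $F_n$. Since $\int|x\cdot y|^p\,dF\le C(\|y\|/\sqrt d)^p$, the error $I(y)=\int|x\cdot y|^p\,d[F_n-F](x)$ satisfies

$$
|I(y)|\le C\varepsilon\,(\|y\|/\sqrt d)^p. \tag{4}
$$

The function $m(s)=\exp(-\sqrt s-1/\sqrt s)$ is analytic for $\operatorname{Re}s>0$, where it obeys $|m(s)|\le\exp\{-(|s|^{1/2}+|s|^{-1/2})/\sqrt2\}$. Its restriction to the imaginary axis is a Schwartz function. By the Paley–Wiener theorem, $m(s)=\int_0^\infty e^{-rs}\varphi(r)\,dr$ for a real, rapidly decreasing function $\varphi$.

Let $\Psi$ be the signed mixture of the $N(0,2r)$ densities with weight $\varphi(r)\,dr$. Its Fourier transform is $m(\omega^2)=e^{-|\omega|-1/|\omega|}$, a Schwartz function vanishing to infinite order at $0$.

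We now use the duality. Away from the origin, the generalized Fourier transform of $|t|^p$ is $-2\Gamma(p+1)\sin(\pi p/2)\,|\omega|^{-1-p}$ (see [8]). Hence, with $Z\sim N(0,1)$,

$$
\int_0^\infty\varphi(r)\,\mathbb E|t+\sqrt{2r}\,Z|^p\,dr=(|\cdot|^p*\Psi)(t)=b_p\,g(t),
$$

and $b_p\ne0$ because $p$ is not an even integer. If $G\sim N(0,I_d)$, then $x\cdot G\sim N(0,1)$ for every unit vector $x$. Therefore

$$
b_p\int g(x\cdot y)\,d[F_n-F](x)=\int_0^\infty\varphi(r)\,\mathbb E\,I(y+\sqrt{2r}\,G)\,dr.
$$

By (4), the right side is at most $C\varepsilon(1+\|y\|/\sqrt d)^p$ in absolute value.

For part (b), write $\int g(x\cdot y)\,d[F_n-F]=\int g'(t)\,[F_n-F]\{x:x\cdot y\ge t\}\,dt$, and use that $g'$ is integrable. ∎

Both applications thus reduce to lower bounds for point sets of small ridge discrepancy.

#### 2.2.2. A sharp lower bound

**Theorem 2** (Sharp rate). *There are $\varepsilon_0,c>0$, depending only on $p$, such that*

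$$
\Delta_p(F_n)\le\varepsilon\quad\text{and}\quad d^{-1/2}\le\varepsilon\le\varepsilon_0 \tag{5}
$$

*imply $n\ge c\,d/\varepsilon^2$.*

The proof bounds the expected trace norm of one random matrix in two ways: from above by $\varepsilon$, and from below by an energy. It relies on four lemmas. We assume (5) for the rest of this subsection, with $\varepsilon_0$ small. In particular, $d\ge\varepsilon_0^{-2}$ is large.

Define

$$
K(s,t)=\mathbb E\big[\xi^2e^{-\xi^2/2}\sin(\xi s)\sin(\xi t)\big],\qquad
X(u,v)=\int K(x\cdot u,\,x\cdot v)\,xx^T\,dF_n(x).
$$

Up to a constant factor, $X(u,v)$ is the difference between the Hessians at $u+v$ and $u-v$ of a Gaussian smoothing of the potential $y\mapsto\int g(x\cdot y)\,dF_n$.

**Lemma 1** (Gaussian perturbation).

*(a) If $B$ is real and symmetric, $\operatorname{tr}B=0$ and $\|B\|_{\rm op}\le1$, then $\int(x^TBx)^2\,dF_n\le C\varepsilon$.*

*(b) For all $u,v\in\mathbb R^d$,*

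$$
\|X(u,v)\|_{S_1}\le C\varepsilon\Big(1+\frac{\|u\|+\|v\|}{\sqrt d}\Big)^p+|\operatorname{tr}X(u,v)|.
$$

*Proof.* Let $B$ be as in (a), and put $Q(x)=x^TBx\in[-1,1]$. A direct computation gives

$$
\int Q^2\,dF=\frac{2\|B\|^2}{d(d+2)}\le\frac2d\le2\varepsilon^2. \tag{6}
$$

For $s\in[0,2]$, let $g_s(t)=\mathbb E[e^{-s\xi^2/2}\cos(\xi t)]$. If $G_B\sim N(0,I+B)$ and $\|x\|=1$, then $\mathbb E\,g(x\cdot(y+G_B))=g_{1+Q(x)}(x\cdot y)$. Averaging Definition 1 over $G_B$ gives

$$
\Big|\int g_{1+Q(x)}(x\cdot y)\,d[F_n-F](x)\Big|\le C\varepsilon\,(1+\|y\|/\sqrt d)^p. \tag{7}
$$

On $[0,2]$, the second derivative of $s\mapsto g_s(0)$ lies between two positive constants. Thus

$$
cQ^2\le g_{1+Q}(0)+g_{1-Q}(0)-2g_1(0)\le CQ^2 .
$$

Apply (7) at $y=0$ to the matrices $B$, $-B$ and $0$, and use (6). This proves (a).

Next, let $h(t)=\frac12\mathbb E[\xi^2e^{-\xi^2/2}\cos(\xi t)]$. Taylor's formula gives $|g_{1+Q}(t)-g_1(t)+Q\,h(t)|\le CQ^2$, uniformly in $t$. By (a) and (6), this remainder has integral at most $C\varepsilon$ under both $F_n$ and $F$. Moreover, (6) and Cauchy–Schwarz give $|\int Q(x)h(x\cdot y)\,dF|\le C\varepsilon$. Applying (7) to $B$ and to $0$, we obtain

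$$
\Big|\int Q(x)\,h(x\cdot y)\,dF_n(x)\Big|\le C\varepsilon\,(1+\|y\|/\sqrt d)^p.
$$

Since $K(s,t)=h(s-t)-h(s+t)$, this bounds $|\operatorname{tr}(BX(u,v))|$ by the first term in (b).

Finally, every symmetric $B'$ with $\|B'\|_{\rm op}\le1$ equals $2B+\beta I$, with $B$ as in (a) and $|\beta|\le1$. Part (b) follows from the duality between the trace norm and the operator norm. ∎

The next lemma is the noncommutative little Grothendieck inequality, due to Pisier [19] and, in this form, to Haagerup [11].

**Lemma 2** ([19, 11]). *Let $\Lambda$ be a linear map from the complex $d\times d$ matrices, equipped with the operator norm, to a Hilbert space. Then there are positive semidefinite matrices $\rho_1,\rho_2$ of trace one such that, for all $B$,*

$$
\|\Lambda B\|^2\le\|\Lambda\|^2\big\{\operatorname{tr}(\rho_1B^*B)+\operatorname{tr}(\rho_2BB^*)\big\}.
$$

We use it to discard the directions in which the point set is irregular. For a tensor $T$ of order four, $T[e]$ denotes its contraction with a vector $e$ in the first slot.

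**Lemma 3** (Regular subspace). *There is a subspace $V\subseteq\mathbb R^d$, with orthogonal projection $\Pi$, such that the following hold with $z=\Pi x$, $T=\int z^{\otimes4}\,dF_n(x)$ and $\eta=\sqrt n\,\|T\|$:*

*(a) $\big\|\int zz^T\,dF_n\big\|_{\rm op}\le16/d$;*

*(b) $\int(z^TBz-\operatorname{tr}B/d)^2\,dF_n\le C\varepsilon\|B\|^2/d$ for every real matrix $B=\Pi B\Pi$;*

*(c) $\eta\ge1/16$;*

*(d) $\|T[e]\|^2\le256\,\eta\,\|T\|^2/d$ for every unit vector $e\in V$.*

*Proof.* Define $(\Lambda B)(x)=x^TBx-\operatorname{tr}B/d$, as an element of $L^2(F_n)$. This depends only on the symmetric, traceless part of $B$. Applying Lemma 1(a) to the real and imaginary parts gives $\|\Lambda\|^2\le C\varepsilon$.

Take $\rho_1,\rho_2$ from Lemma 2 and put $\rho=\operatorname{Re}(\rho_1+\rho_2)/2$. This matrix is positive semidefinite with trace one, and $\|\Lambda B\|^2\le C\varepsilon\operatorname{tr}(\rho B^2)$ for real symmetric $B$.

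The matrix $\rho+\int xx^T\,dF_n$ has trace $2$. Let $V_0$ be spanned by its eigenvectors with eigenvalue at most $16/d$. Then $\dim V_0\ge7d/8$, and every subspace of $V_0$ satisfies (a) and (b).

Now let $V$ be any subspace of dimension $k\ge d/2$, and write $T_V$ and $\eta_V$ for the associated quantities. Lemma 1(a), with $B=\Pi-(k/d)I$, gives $\int\|z\|^2\,dF_n\ge\frac12-\sqrt{C\varepsilon}\ge\frac14$. The squared norm of $T_V$ is an energy with a nonnegative kernel, so it is at least its diagonal part:

$$
\|T_V\|^2=\sum_{i,j}w_iw_j(z_i\cdot z_j)^4\ \ge\ \sum_iw_i^2\|z_i\|^8\ \ge\ \frac1n\Big(\sum_iw_i\|z_i\|^4\Big)^2\ \ge\ \frac1{256\,n}.
$$

Thus every such $V$ satisfies (c).

Among the subspaces of $V_0$ of dimension at least $d/2$, choose $V$ to maximize

$$
\frac{\dim V}{d}+\frac1{128\,\eta_V}.
$$

A maximizer exists by compactness. The second term is at most $1/8$, so comparison with $V_0$ gives $\dim V\ge3d/4$.

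For a unit vector $e\in V$, the subspace $V'=V\cap e^\perp$ is therefore admissible. It satisfies $\|T_{V'}\|^2\le\|T\|^2-\|T[e]\|^2$. By maximality and the convexity of $s\mapsto s^{-1/2}$,

$$
\frac{128}{d}\ \ge\ \frac1{\eta_{V'}}-\frac1{\eta_V}\ \ge\ \frac{\|T[e]\|^2}{2\sqrt n\,\|T\|^3}.
$$

This is (d). ∎

From now on, identify $V$ with $\mathbb R^k$, and let $u,v$ be independent standard Gaussian vectors in $V$. Define a tensor $R$ and a symmetric random matrix $Y$ by

$$
R_{ablm}=T_{ablm}-d^{-2}(\delta_{al}\delta_{bm}+\delta_{am}\delta_{bl}),\qquad Y_{ab}=\sum_{l,m}R_{ablm}\,u_lv_m .
$$

We will test $X(u,v)$ against $Y$. The last lemma shows that large eigenvalues contribute little to $Y$.

**Lemma 4** (Fourth moment). *Suppose $\|T\|\ge1/d$, and put $\tau=\sqrt{\eta/d}\,\|T\|+\varepsilon/d$. Then $\mathbb E\operatorname{tr}Y^4\le C\tau^2\|T\|^2$.*

*Proof.* Let $M=\sum_l\gamma_lA_l$, where the $\gamma_l$ are independent standard normals and the $A_l$ are real rectangular matrices. Wick's formula gives

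$$
\mathbb E\operatorname{tr}(MM^T)^2\le\operatorname{tr}\Big(\sum_lA_lA_l^T\Big)^2+2\operatorname{tr}\Big(\sum_lA_l^TA_l\Big)^2. \tag{8}
$$

Indeed, two of the three pairings give the two traces on the right. The third is $\sum_{l,l'}\operatorname{tr}(A_lA_{l'}^T)^2\le\sum_{l,l'}\|A_lA_{l'}^T\|^2=\operatorname{tr}(\sum_lA_l^TA_l)^2$.

Apply (8) first in $u$, with $v$ fixed. The coefficient matrices are symmetric, so $\mathbb E_u\operatorname{tr}Y^4\le3\operatorname{tr}(WW^T)^2$, where $W$ is the $k\times k^2$ matrix $W_{a,(b,l)}=\sum_mR_{ablm}v_m$. Applying (8) to $W$ then yields

$$
\mathbb E\operatorname{tr}Y^4\le3\|R^{(1)}\|_{S_4}^4+6\|R^{(2)}\|_{S_4}^4. \tag{9}
$$

Here $R^{(1)}$ is $R$ arranged as a matrix with rows $a$ and columns $(b,l,m)$. Similarly, $R^{(2)}$ has rows $(b,l)$ and columns $(a,m)$. Both have Euclidean norm $\|R\|\le\|T\|+2/d\le3\|T\|$.

Consider $R^{(1)}$. By Lemma 3(c) and (d),

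$$
\|R^{(1)}\|_{\rm op}\le16\sqrt{\eta/d}\,\|T\|+2d^{-3/2}\le C\tau .
$$

Hence $\|R^{(1)}\|_{S_4}^4\le\|R^{(1)}\|_{\rm op}^2\|R\|^2\le C\tau^2\|T\|^2$.

Consider next $R^{(2)}$, viewed as a bilinear form on real $k\times k$ matrices. With $\Lambda B=z^TBz-\operatorname{tr}B/d$, we have

$$
\begin{aligned}
R^{(2)}(B,B')&=\int(z^TBz)(z^TB'z)\,dF_n-\frac{\operatorname{tr}(BB')+\operatorname{tr}B\,\operatorname{tr}B'}{d^2}\\
&=\Big\{\int\Lambda B\,\Lambda B'\,dF_n-\frac{\operatorname{tr}(BB')}{d^2}\Big\}
+\Big\{\frac{\operatorname{tr}B}{d}\int\Lambda B'\,dF_n+\frac{\operatorname{tr}B'}{d}\int\Lambda B\,dF_n\Big\}.
\end{aligned}
$$

Call the two forms in braces $R'$ and $R''$. By Lemma 3(b), $\|R'\|_{\rm op}\le C\varepsilon/d+d^{-2}\le C\varepsilon/d$. The form $R''$ has rank at most two. Since $|\operatorname{tr}B|\le\sqrt d\,\|B\|$, Lemma 3(b) also gives $\|R''\|_{\rm op}\le C\sqrt\varepsilon/d$. In particular, $\|R'\|\le\|R\|+\|R''\|\le C\|T\|$. It follows that

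$$
\|R^{(2)}\|_{S_4}^4\le C\Big(\frac{\varepsilon^2}{d^2}\|T\|^2+\frac{\varepsilon^2}{d^4}\Big)\le C\tau^2\|T\|^2 .
$$

Substituting both estimates into (9) proves the lemma. ∎

The lemmas now combine as follows.

*Proof (Theorem 2).* Let $c_0>0$ be a small constant. If $n>c_0d^2$, the conclusion holds because $d\ge\varepsilon^{-2}$. Assume therefore that $n\le c_0d^2$. Lemma 3(c) then gives

$$
1/d\le16\sqrt{c_0}\,\|T\|, \tag{10}
$$

so Lemma 4 applies. Put

$$
\tilde X=\Pi\,X(u,v)\,\Pi=\int K(z\cdot u,\,z\cdot v)\,zz^T\,dF_n .
$$

*Upper bounds.* For $z,z'\in V$ and $s,s'>0$,

$$
\mathbb E[\sin(s\,z\cdot u)\sin(s'z'\cdot u)]=e^{-(s^2\|z\|^2+s'^2\|z'\|^2)/2}\sinh(ss'\,z\cdot z').
$$

This is at most $ss'|z\cdot z'|$ in absolute value, because $|\sinh r|\le|r|e^{|r|}$. Since $u$ and $v$ are independent and identically distributed,

$$
0\le\mathbb E\big[K(z\cdot u,z\cdot v)\,K(z'\cdot u,z'\cdot v)\big]\le C(z\cdot z')^2 .
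$$

This has two consequences. First,

$$
\mathbb E\|\tilde X\|^2\le C\sum_{i,j}w_iw_j(z_i\cdot z_j)^4=C\|T\|^2. \tag{11}
$$

Second, $\operatorname{tr}X(u,v)=\int K(z\cdot u,z\cdot v)\,dF_n$ has second moment at most $C\|\int zz^T\,dF_n\|^2$. By Lemma 3(a), this is at most $C/d\le C\varepsilon^2$. Lemma 1(b) therefore gives

$$
\mathbb E\|\tilde X\|_{S_1}\le\mathbb E\|X(u,v)\|_{S_1}\le C\varepsilon. \tag{12}
$$

*Correlation with $Y$.* Gaussian integration by parts gives

$$
\mathbb E[K(z\cdot u,z\cdot v)\,u_lv_m]=\kappa(z)\,z_lz_m,\qquad \kappa(z)=\mathbb E\big[\xi^4e^{-\xi^2/2-\xi^2\|z\|^2}\big].
$$

For $\|z\|\le1$, we have $c\le\kappa(z)\le C$. Hence

$$
\mathbb E\operatorname{tr}(\tilde XY)=\sum_iw_i\,\kappa(z_i)\Big\{\sum_jw_j(z_i\cdot z_j)^4-\frac{2\|z_i\|^4}{d^2}\Big\}\ge c\|T\|^2-\frac{C}{d^2}.
$$

By (10), the right side is at least $c_1\|T\|^2$ for a constant $c_1>0$, once $c_0$ is small enough.

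*Truncation.* For $\theta>0$, write $Y=Y'+Y''$, where $Y'$ retains the eigenvalues of $Y$ in $[-\theta,\theta]$. Then $\|Y'\|_{\rm op}\le\theta$ and $\|Y''\|^2\le\theta^{-2}\operatorname{tr}Y^4$. By (11), (12), Lemma 4 and Cauchy–Schwarz,

$$
c_1\|T\|^2\le\theta\,\mathbb E\|\tilde X\|_{S_1}+\big(\mathbb E\|\tilde X\|^2\;\mathbb E\|Y''\|^2\big)^{1/2}\le C\theta\varepsilon+\frac{C\tau}{\theta}\|T\|^2 .
$$

Taking $\theta$ to be a large constant multiple of $\tau$, we get

$$
\|T\|^2\le C\varepsilon\tau=C\varepsilon\sqrt{\eta/d}\,\|T\|+C\varepsilon^2/d .
$$

One of the two terms on the right is at least $\|T\|^2/2$. Since $\|T\|^2=\eta^2/n$, either $\eta/n\le C\varepsilon^2/d$ or $\eta^2/n\le C\varepsilon^2/d$. As $\eta\ge1/16$, both cases give $n\ge c\,d/\varepsilon^2$. ∎

Informally, the energy makes the Euclidean norm of the Hessian at least of order $n^{-1/2}$, while the discrepancy controls its trace norm. Lemmas 3 and 4 supply the factor $\sqrt d$ between the two. The truncation step is borrowed from the fourth-moment proof of the noncommutative Khintchine inequality for the trace norm [15, 12].

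#### 2.2.3. A lower bound at high accuracy

The preceding proof uses fourth moments of $F_n$, which can agree exactly with those of $F$ once $n$ is of order $d^2$. Smaller values of $\varepsilon$ require a different argument.

**Theorem 3** (High accuracy). *There are $\varepsilon_0,c>0$, depending only on $p$, such that if $\Delta_p(F_n)\le\varepsilon\le\varepsilon_0$ and $d\ge32\log(1/\varepsilon)$, then*

$$
n\ge\frac{c\,d}{\varepsilon^2\log^{3p+4}(1/\varepsilon)}.
$$

*Proof.* Let $G\sim N(0,I_d)$ be independent of $\xi$. Put $\zeta=\xi\|G\|/\sqrt d$ and $g^*(t)=\mathbb E\cos(\zeta t)$. If $x\sim F$ is independent of $G$, then $\|G\|x$ is standard Gaussian. Hence $\int g^*(x\cdot y)\,dF=\mathbb E\,e^{-\xi^2\|y\|^2/(2d)}$. Averaging Definition 1 over $\|G\|$ gives

$$
\Big|\int g^*(x\cdot y)\,dF_n\Big|\le C\varepsilon\,(1+\|y\|/\sqrt d)^p+\mathbb E\,e^{-\xi^2\|y\|^2/(2d)}. \tag{13}
$$

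Set $L=\{2\log(1/\varepsilon)\}^{3/2}\ge1$. The density of $\xi$ is at most $Ce^{-1/(2\xi)}$ on $(0,1]$, so

$$
\mathbb E\,e^{-\xi^2L^2/2}\le\mathbb P(\xi\le L^{-2/3})+e^{-L^{2/3}/2}\le C\varepsilon. \tag{14}
$$

Let $u,v$ now be independent $N(0,L^2I_d)$ vectors, and define

$$
K_i=\mathbb E_\zeta[\sin(\zeta\,x_i\cdot u)\sin(\zeta\,x_i\cdot v)],\qquad A=\sum_iw_iK_i .
$$

Then $|K_i|\le1$ and $2A=\int\{g^*(x\cdot(u-v))-g^*(x\cdot(u+v))\}\,dF_n$. We estimate the moment of $A$ of order $2k$, where

$$
k=\min\big\{n,\ \lfloor d/(32\log(1/\varepsilon))\rfloor\big\}\ge1 .
$$

*Upper bound.* By the usual $\chi^2$ tail bounds, both $\|u+v\|$ and $\|u-v\|$ lie in $[L\sqrt d,\,2L\sqrt d]$, except on an event of probability at most $4e^{-d/16}\le4\varepsilon^{2k}$. Outside this event, (13) and (14) give $|A|\le C\varepsilon L^p$. Since $|A|\le1$ always,

$$
(\mathbb EA^{2k})^{1/(2k)}\le C\varepsilon L^p. \tag{15}
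$$

*Lower bound.* All mixed moments of the $K_i$ are nonnegative. Indeed, with independent copies $\zeta_r$ of $\zeta$,

$$
\mathbb E\prod_{r=1}^{2k}K_{i_r}=\mathbb E_{\zeta_1,\dots,\zeta_{2k}}\Big(\mathbb E_u\prod_{r=1}^{2k}\sin(\zeta_r\,x_{i_r}\cdot u)\Big)^2\ge0 .
$$

In the expansion of $\mathbb EA^{2k}$, we may therefore keep only the terms in which every index occurs an even number of times. With independent uniform signs $s_i$, this says

$$
\mathbb EA^{2k}\ge\mathbb E\Big(\sum_is_iw_iK_i\Big)^{2k}.
$$

The norm $b\mapsto\{\mathbb E(\sum_is_ib_i)^{2k}\}^{1/(2k)}$ on $\mathbb R^n$ is invariant under permutations and sign changes. It thus does not increase when every $b_i$ is replaced by $n^{-1}\sum_j|b_j|$. Moreover,

$$
\mathbb E\Big(\sum_{i=1}^ns_i\Big)^{2k}\ge\binom nk\frac{(2k)!}{2^k}\ge\Big(\frac{2nk}{e^2}\Big)^k .
$$

The $K_i$ are identically distributed, so Jensen's inequality yields

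$$
(\mathbb EA^{2k})^{1/(2k)}\ge c\sqrt{k/n}\;\mathbb E|K_1|. \tag{16}
$$

It remains to bound $\mathbb E|K_1|$. With $\zeta'$ an independent copy of $\zeta$,

$$
\mathbb E|K_1|\ge\mathbb EK_1^2=\tfrac14\,\mathbb E\Big(e^{-L^2(\zeta-\zeta')^2/2}-e^{-L^2(\zeta+\zeta')^2/2}\Big)^2 .
$$

Uniformly in $d$, the ratio $\|G\|/\sqrt d$ lies in $[1/2,2]$ with probability bounded below. The density of $\zeta$ is therefore at least $c$ on $[1,2]$. So the event $\{\zeta,\zeta'\in[1,2],\ |\zeta-\zeta'|\le1/L\}$ has probability at least $c/L$. On this event, the expression in parentheses is at least $e^{-1/2}-e^{-2}$. Hence $\mathbb E|K_1|\ge c/L$.

Combining this with (15) and (16) gives $k/n\le C\varepsilon^2L^{2p+2}$. For small $\varepsilon_0$, the right side is less than one. Then $k<n$, and so $k\ge d/(64\log(1/\varepsilon))$. The theorem follows. ∎

The positivity of the mixed moments is Ginibre's duplicate-variable device [9]. The use of a power of order $d/\log(1/\varepsilon)$ parallels Alon's rank bound for perturbed identity matrices and its application to small-bias sets [1].

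## 3. Applications

### 3.1. Euclidean sections and zonotopes

**Theorem 4** (Dvoretzky's theorem for $\ell_p^n$). *Let $p>0$ not be an even integer, and let $0<\varepsilon<1/2$. Then:*

*(a) $n_p(d,\varepsilon)\ge c\,d\,\min\{\varepsilon^{-2},d\}$;*

*(b) $n_p(d,\varepsilon)\ge c\,d\,\varepsilon^{-2}\log^{-(3p+4)}(1/\varepsilon)$, provided $d\ge32\log(1/\varepsilon)$.*

*In particular, $n_p(d,\varepsilon)\asymp d/\varepsilon^2$ for $1\le p<2$ and $d\ge\varepsilon^{-2}$. All constants depend only on $p$.*

*Proof.* Take nonzero vectors $\mathbf a_i$ satisfying (1). They span $\mathbb R^d$, so $n\ge d$. Put $x_i=\mathbf a_i/\|\mathbf a_i\|$, and choose $w_i$ proportional to $\|\mathbf a_i\|^p$. Then (3) holds, and Theorem 1(a) gives $\Delta_p(F_n)\le C_1\varepsilon$ for a constant $C_1\ge1$.

For (a), let $\varepsilon'=\max\{C_1\varepsilon,d^{-1/2}\}$. If $\varepsilon'\le\varepsilon_0$, apply Theorem 2 with $\varepsilon'$. Otherwise $\min\{\varepsilon^{-2},d\}$ is bounded by a constant, and $n\ge d$ suffices.

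For (b), apply Theorem 3 with $C_1\varepsilon$ if $C_1\varepsilon\le\varepsilon_0$, and use $n\ge d$ otherwise. The last assertion combines (a) with (2). ∎

Equivalently, for $1\le p<2$ and $n^{-1/4}\le\varepsilon<1/2$, the largest dimension of a $(1+\varepsilon)$-Euclidean subspace of $\ell_p^n$ is of order $\varepsilon^2n$. For $p=1$ and $d\ge\varepsilon^{-2}$, a zonotope needs order $d/\varepsilon^2$ segments, whatever their lengths, to approximate the ball within $1+\varepsilon$.

Some restrictions of this kind are necessary. If $p$ is an even integer, then $\ell_2^d$ embeds isometrically into some $\ell_p^n$. If $d$ is fixed, then $n_1(d,\varepsilon)$ grows like a smaller power of $1/\varepsilon$ [4, 17, 21].

Theorem 4 may also be compared with the bound $\varepsilon^{-2}/\mathrm{polylog}(1/\varepsilon)$ of Li, Wang and Woodruff [14] for embedding the *worst* $d$-dimensional subspace of $L_p$. Results of that type use specially constructed subspaces and do not apply to Euclidean space. Conversely, $\ell_2^d$ is a subspace of $L_p$, so Theorem 4 applies to their problem as well.

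### 3.2. Spherical cap discrepancy

Let $n_{\rm cap}(d,\varepsilon)$ be the least $n$ for which some $F_n$ has $D(F_n)\le\varepsilon$. Half-spaces have VC dimension $d+1$, so an MC sample satisfies $\mathbb E\,D(F_n)\le C\sqrt{d/n}$ (see [22, 13]).

In the other direction, Beck [2] proved $D(F_n)\ge c(d)\,n^{-1/2-1/(2d-2)}$, and explicit constants are given in [3]. These bounds pass through the $L_2$ cap discrepancy, which does not grow with the dimension [6]. They therefore cannot detect the factor $\sqrt d$.

**Theorem 5** (Inverse cap discrepancy). *For $0<\varepsilon<1/2$, with absolute constants,*

$$
c\,d\,\min\{\varepsilon^{-2},d\}\le n_{\rm cap}(d,\varepsilon)\le C\,d/\varepsilon^2 .
$$

*If $d\ge32\log(1/\varepsilon)$, then also $n_{\rm cap}(d,\varepsilon)\ge c\,d\,\varepsilon^{-2}\log^{-4}(1/\varepsilon)$.*

*Proof.* The upper bound is the MC estimate above. If $n<d$, the points lie in a hyperplane through the origin, and hence in a closed hemisphere. This forces $D(F_n)\ge1/2$, so $n_{\rm cap}(d,\varepsilon)\ge d$. The lower bounds now follow as in Theorem 4, using Theorem 1(b) and $p=0$. ∎

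Thus, for $d\le n\le c\,d^2$, the smallest cap discrepancy of $n$ weighted points is of order $\sqrt{d/n}$. In this range, no method of choosing representative points, support points included, improves on MC in cap discrepancy by more than a constant factor.

## 4. Conclusion and future work

We have shown that the bound $O(d/\varepsilon^2)$ attained by random directions is optimal for almost isometric embeddings of $\ell_2^d$ into $\ell_p^n$ with $1\le p<2$, for approximating the ball by zonotopes, and for spherical cap discrepancy. The lower bounds match up to constants when $d\ge\varepsilon^{-2}$, and so for every fixed $\varepsilon$ in high dimensions.

Two questions remain. First, for $32\log(1/\varepsilon)\le d\ll\varepsilon^{-2}$, our bounds match only up to a power of $\log(1/\varepsilon)$, which we have not optimized. Closing this gap by the method of Theorem 2 would require an analogue of Lemma 4 for tensors of higher order. Second, our arguments use nonnegative weights, and we do not know whether signed weights can do better.
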